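\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\ba}{\mathbf a}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Algebraically independent $p$-adic logarithms]
{On algebraically independent $p$-adic logarithms\\ as the prime varies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a nonzero algebraic number $a$, let $\ell(a)$ be the sequence of
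$p$-adic logarithms $\log_p(a^{p-1})$, taken up to finitely many primes.
Rosen's period conjecture predicts that multiplicatively independent
numbers give algebraically independent sequences. We prove that
algebraically independent pairs exist: if $a,b_1,b_2,b_3$ are
multiplicatively independent, then $\ell(a)$ and $\ell(b_i)$ are
algebraically independent for some $i$. In particular, $\ell(2)$ and
$\ell(r)$ are algebraically independent for all odd primes $r$ with at
most two exceptions, and so are $\ell(2)$ and $\ell(2-e^{2\pi i/5})$.
We deduce this from a lower bound for the number of linearly independent
monomials in $a_1^{p-1},\ldots,a_s^{p-1}$ modulo $p^v$.
\end{abstract}

\subjclass[2020]{Primary 11J85; Secondary 11A07, 11J61}
\maketitle

\section{Introduction}

For an odd prime $p$ and a unit $a$ of $\Z_p$, let
$q_p(a)=(a^{p-1}-1)/p$ be the Fermat quotient, and put
\[
\ell_p(a)=\log_p(a^{p-1})=\sum_{k=1}^\infty\frac{(-1)^{k-1}}k\,p^kq_p(a)^k.
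\]
These logarithms occur in many congruences. For instance, a congruence of
E. Lehmer \cite{Le} can be written as
\[
\sum_{j=1}^{(p-1)/2}\frac1j\equiv-\frac{2\ell_p(2)}p\pmod{p^2}\qquad(p>3).
\]

Fix $p$, and let $a_1,\ldots,a_s\in\Z_p^\times$ be algebraic and
multiplicatively independent. The numbers $\ell_p(a_i)$ are transcendental
by Mahler \cite{M}, and linearly independent over the algebraic numbers by
Brumer \cite{B}. Certain determinantal relations can also be excluded (see
\cite{Da}). These numbers are conjectured to be algebraically independent
(see \cite[Conjecture 3.10]{CM}). However, it is not known that there exist
even two algebraically independent logarithms of algebraic numbers (see
\cite{W2}), and to our knowledge this is as open in $\Q_p$ as in
$\mathbb C$.

In 2018 J. Rosen \cite{Ro} proposed to study $p$-adic periods for all $p$
together, in the ring
\[
\cR=\prod_p\Q_p\Big/\bigoplus_p\Q_p,
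\]
and he formulated an analogue of Grothendieck's period conjecture there.
For Kummer motives it says that $\mathbf p=(p)_p$ and the elements
$\ell(a_i)=(\ell_p(a_i))_p$ are algebraically independent whenever
$a_1,\ldots,a_s\in\Q^\times$ are multiplicatively independent. The case
$s=1$ follows from Mahler's theorem. Irrationality and transcendence of
single sequences modulo $p$ have been studied by Luca and Zudilin
\cite{LZ}, Matsusaka and Seki \cite{MS}, and Evans \cite{E}. We know of no
earlier result giving two algebraically independent elements
$\ell(a),\ell(b)$.

The purpose of this paper is to show that such pairs exist.

To obtain explicit pairs we work over a number field $K$. By a
\emph{prime} of $K$ we always mean a prime ideal $\fp$ whose completion is
$\Q_p$, or equivalently an embedding of $K$ into some $\Q_p$. The letter
$p$ denotes the norm of $\fp$, and elements of $K$ are read in $\Q_p$
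through $\fp$. For $a\in K^\times$ we thus have $\ell_\fp(a)\in p\Z_p$ for
all but finitely many $\fp$, and hence an element $\ell(a)$ of the
$K$-algebra
\[
\cR_K=\prod_\fp\Q_p\Big/\bigoplus_\fp\Q_p.
\]
Note that $\cR_\Q=\cR$. The upper and lower densities of a set $\cP$ of
primes are the upper and lower limits of
$|\{\fp\in\cP:p\le X\}|/(X/\log X)$ as $X\to\infty$. By the prime ideal
theorem, the set of all primes has density $1$.

Given $a_1,\ldots,a_s\in K^\times$, an infinite set $\cP$ of primes and a
positive integer $v$, consider the $K$-algebra
\[
\cA_v(\cP)=\prod_{\fp\in\cP}\Z/p^v\Z\Big/\bigoplus_{\fp\in\cP}\Z/p^v\Z.
\]
Let $\lambda_v(\cP)$ be the dimension over $K$ of the subalgebra generated
by the sequences $(a_1^{p-1})_\fp,\ldots,(a_s^{p-1})_\fp$. This subalgebra
is spanned by the products
\begin{equation}\label{1.1}
p^{k_1+\cdots+k_s}q_p(a_1)^{k_1}\cdots q_p(a_s)^{k_s}
\qquad(k_1+\cdots+k_s<v).
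\end{equation}

We begin by limiting the congruences that can hold among these products.

\begin{theorem}\label{T1}
Let $a_1,\ldots,a_s\in K^\times$ be multiplicatively independent, and let
$0<\delta<1$ and $0<\kappa<2s/(s+3)$. There is a number $v_0$, depending
only on $K,a_1,\ldots,a_s,\delta$ and $\kappa$, such that
\begin{equation}\label{1.2}
\lambda_v(\cP)>v^\kappa
\end{equation}
for every integer $v\ge v_0$ and every set $\cP$ of primes with upper
density greater than $\delta$.
\end{theorem}

\begin{remark}
When $K=\Q$ and $\cP$ consists of all primes, the strong form of Rosen's
conjecture predicts that the products \eqref{1.1} are linearly
independent, so that $\lambda_v(\cP)=\binom{v+s-1}s$. For our purpose the
point of \eqref{1.2} is that we may take $\kappa>1$ as soon as $s\ge4$.
\end{remark}

\begin{corollary}\label{C1}
Let $a_1,\ldots,a_s\in K^\times$ be multiplicatively independent, with
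$s\ge4$. Let $f_1,\ldots,f_r\in K[[u_1,\ldots,u_s]]$, and suppose that
\[
A=K[[u_1,\ldots,u_s]]/(f_1,\ldots,f_r)
\]
has Krull dimension at most one. For any $0<\delta<1$ and all large $v$,
the primes satisfying
\begin{equation}\label{1.3}
f_j(\ell_\fp(a_1),\ldots,\ell_\fp(a_s))\equiv0\pmod{p^v}
\qquad(j=1,\ldots,r)
\end{equation}
have upper density at most $\delta$. In \eqref{1.3} the terms of $f_j$ of
degree at least $v$ are omitted.
\end{corollary}

\begin{proof}
Let $\cP$ be the set of these primes, which we may assume infinite, and let
$\fm=(u_1,\ldots,u_s)$. The substitution $u_i\mapsto(\ell_\fp(a_i))_\fp$
defines a homomorphism $A/\fm^vA\to\cA_v(\cP)$. It sends $e^{u_i}$ to
$(a_i^{p-1})_\fp$, because $p^k/k!\in p^v\Z_p$ for $k\ge v$ and $p>v$.
Hence $\lambda_v(\cP)\le\dim_KA/\fm^vA$. By the Hilbert--Samuel theorem,
the right side is at most $cv$ with $c$ depending only on $A$. Now apply
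Theorem \ref{T1} with $1<\kappa<8/7$.
\end{proof}

Exact relations between pairs of logarithms are the subject of the next
result.

\begin{theorem}\label{T2}
Let $a,b_1,b_2,b_3\in K^\times$ be multiplicatively independent, and let
$P_1,P_2,P_3\in K[X,Y]$ be nonzero. Then the primes satisfying
\begin{equation}\label{1.4}
P_i(\ell_\fp(a),\ell_\fp(b_i))=0\qquad(i=1,2,3)
\end{equation}
have density zero. In particular, for at least one $i$ the elements
$\ell(a)$ and $\ell(b_i)$ of $\cR_K$ are algebraically independent over
$K$.
\end{theorem}

\begin{corollary}\label{C2}
{\rm(i)} Let $q$ be a prime number. For all prime numbers $r\ne q$ with at
most two exceptions, the elements $\ell(q)$ and $\ell(r)$ of $\cR$ are
algebraically independent over $\Q$.

{\rm(ii)} Let $a\in\Q^\times$ and $\beta\in K^\times$. If $a$ and three of
the conjugates of $\beta$ over $\Q$ are multiplicatively independent, then
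$\ell(a)$ and $\ell(\beta)$ are algebraically independent over $K$. This
applies to $a=2$ and $\beta=2-e^{2\pi i/5}$.
\end{corollary}

\begin{remark}
These results settle the existence of two algebraically independent
logarithms in Rosen's ring, but they fall short of his conjecture for
Kummer motives. The polynomials in \eqref{1.4} may not depend on $\fp$. So
we do not obtain independence over $\Q(\mathbf p)$, and we prove nothing
for an individual prime.
\end{remark}

The exponent $2s/(s+3)$ is at most $1$ for $s\le3$ and is always less than
$2$. Thus the following questions remain open.

\begin{problem}
Are $\ell(2)$ and $\ell(3)$ algebraically independent? Are there rational
numbers $a,b,c$ for which $\ell(a),\ell(b),\ell(c)$ are algebraically
independent?
\end{problem}

\begin{remark}
Our proof uses an auxiliary polynomial and extrapolation in the manner of
Gel'fond. The idea of playing congruences modulo many primes against an
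exponential bound goes back to Hall \cite{H} and Ruzsa \cite{Ru}; Perelli
and Zannier \cite{PZ} combined it with Siegel's lemma. Here the
extrapolation yields far fewer zeros than were imposed at the start. We
therefore take only slightly more unknowns than equations, and finish with
a zero estimate that loses no constant factor.
\end{remark}

Section 2 contains the lemmas we need. Theorem \ref{T1} is proved in
Section 3, and Section 4 derives Theorem \ref{T2} and Corollary \ref{C2}.

\section{Some lemmas}

Let $\N=\{0,1,2,\ldots\}$ and let $\cO$ be the ring of integers of $K$.
For $z\in K$ we write $\|z\|$ for the largest absolute value of a conjugate
of $z$. For a polynomial $F$ in $x$, and possibly in other variables, we
set
\[
F^{[i]}=\frac1{i!}\frac{\partial^iF}{\partial x^i}.
\]

\begin{lemma}[Siegel; see {\cite[Chapter I, \S2]{La}}]\label{L1}
There is a constant $c$, depending only on $K$, with the following
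property. Any system of $R\ge1$ homogeneous linear equations in $U>R$
unknowns, whose coefficients $z$ lie in $\cO$ and satisfy $\|z\|\le B$
with $B\ge1$, has a nonzero solution in $\cO^U$ whose coordinates $w$
satisfy $\|w\|\le c(cUB)^{R/(U-R)}$.
\end{lemma}

\begin{lemma}\label{L2}
Let $\cP$ be a set of primes with upper density greater than $\delta>0$,
and let $T\ge16/\delta$ and $t$ be positive integers. For infinitely many
positive integers $M$, there is a set $\cN$ of at least $\delta TM/8$
integers in $(2M,(T+1)M]$ such that the sums
\[
W(n)=\sum_{\substack{\fp\in\cP\\ n-M\le p<n}}\log p
\]
satisfy $W(n+j)\ge\delta M/3$ for all $n\in\cN$ and $0\le j<t$.
\end{lemma}

\begin{proof}
By the prime ideal theorem, summing over all primes $\fp$ with $p\le X$
gives
\begin{equation}\label{2.1}
\sum\log p=X+o(X)\qquad\text{and}\qquad\sum\log(X/p)=o(X).
\end{equation}
So there are infinitely many $M$ with
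$\sum_{\fp\in\cP,\,p\le TM}\log p>\delta TM$. Take a large such $M$. Each
prime in the last sum occurs in $W(n)$ for $M$ values of $n\le(T+1)M$.
Also, $W(n)\le2M$ for all $n\le(T+1)M$ by \eqref{2.1}.

Let $\cN$ consist of the integers $n\in(2M,(T+1)M]$ with
$W(n)\ge\delta M/2$. Then
\[
\delta TM^2<\sum_{n=1}^{(T+1)M}W(n)\le4M^2+\frac\delta2TM^2+2M|\cN|.
\]
As $4\le\delta T/4$, we get $|\cN|\ge\delta TM/8$. Finally, for $n\in\cN$
and $0\le j<t$ we have
\[
W(n+j)\ge W(n)-t[K:\Q]\log n\ge\delta M/3,
\]
since $M$ is large.
\end{proof}

\begin{lemma}\label{L3}
Let $H$ be a positive integer and let $d_H$ be the least common multiple
of $1,\ldots,H$. For $l\in\N$ write $l=gH+h$ with $0\le h<H$, and put
\[
\Delta_l(x)=\binom xH^g\binom xh.
\]
Then $\Delta_l$ has degree $l$, and $\Delta_l\in\Z_p[x]$ for $p>H$. For all
$i,n\in\N$,
\begin{equation}\label{2.2}
d_H^i\Delta_l^{[i]}(n)\in\Z\qquad\text{and}\qquad
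|\Delta_l^{[i]}(n)|\le e^{l+H}\Big(1+\frac nH\Big)^l.
\end{equation}
\end{lemma}

\begin{proof}
Only \eqref{2.2} needs an argument. For $1\le k\le H$,
\[
\binom{d_Hz}k=\frac{d_Hz}k\prod_{0<j<k}\Big(\frac{d_Hz}j-1\Big)\in\Z[z].
\]
By Vandermonde's convolution, $\binom{n+d_Hz}k\in\Z[z]$ for $0\le k\le H$.
Hence $\Delta_l(n+d_Hz)\in\Z[z]$, which is the first assertion.

If $z$ is a complex number with $|z-n|=1$, and $0\le k\le H$, then
\[
\bigg|\binom zk\bigg|\le\frac{(n+H)^k}{k!}\le e^H\Big(1+\frac nH\Big)^k.
\]
So $|\Delta_l(z)|\le e^{l+H}(1+n/H)^l$ on this circle, and Cauchy's
inequality gives the second assertion.
\end{proof}

\begin{remark}
Lemma \ref{L3} is well known. Binomial polynomials were brought into
transcendence proofs by Fel'dman, and this variant is due to Matveev (see
\cite{W1}).
\end{remark}

\begin{lemma}\label{L4}
Let $G\in\Z_p[x]$, $m\in\Z$ and $n=m+p$. Let $i,\mu,v\in\N$ with
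$i+\mu\le v$. Suppose that
\[
G^{[j]}(m)\equiv0\pmod{p^v}\quad(0\le j<\mu),\qquad
G^{[j]}(n)=0\quad(0\le j<i).
\]
Then $G^{[i]}(n)\equiv0\pmod{p^\mu}$.
\end{lemma}

\begin{proof}
Write $G(x)=(x-n)^iV(x)$ with $V\in\Z_p[x]$. Then $V(n)=G^{[i]}(n)$ and
\[
G(m+pz)=p^i(z-1)^iV(m+pz).
\]
For $j<\mu$, the coefficient of $z^j$ on the left is divisible by $p^v$.
Since $(z-1)^i$ is a unit of $\Z[[z]]$, the coefficient of $z^j$ in
$V(m+pz)$ is divisible by $p^{v-i}$, and hence by $p^\mu$. For $j\ge\mu$
this coefficient is $p^jV^{[j]}(m)$, which is also divisible by $p^\mu$.
Now put $z=1$.
\end{proof}

From now on $a_1,\ldots,a_s\in K^\times$ are multiplicatively independent.
For $y=(y_1,\ldots,y_s)$, $\alpha\in\N^s$ and $n\in\Z$ we write
\[
y^\alpha=\prod_{i=1}^sy_i^{\alpha_i},\qquad
\ba^n=(a_1^n,\ldots,a_s^n),\qquad
\ba^{n\alpha}=\prod_{i=1}^sa_i^{n\alpha_i},
\]
and $\ba^ny=(a_1^ny_1,\ldots,a_s^ny_s)$. Given an ideal $I$ of $K[y]$ and
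a finite set $S\subset\N^s$, let $r(S)$ be the dimension of the subspace of
$K[y]/I$ spanned by the monomials $y^\alpha$ with $\alpha\in S$.

\begin{lemma}\label{L5}
Let $S\subset\N^s$ have $t\ge1$ elements, and let
\[
F(x,y)=\sum_{\alpha\in S}F_\alpha(x)y^\alpha,
\]
where each $F_\alpha\in K[x]$ is nonzero and has degree less than $L$. Let
$\mu\ge1$ and $M>t$ be integers, and let $\cN$ be a finite set of integers
greater than $M$. Suppose that for all $0\le i<\mu$,
\begin{align}
F^{[i]}(m,\ba^my)&\in I&&(1\le m\le M),\label{2.3}\\
F^{[i]}(n+j,\ba^{n+j-1})&=0&&(n\in\cN,\ 0\le j<t).\label{2.4}
\end{align}
Then
\begin{equation}\label{2.5}
\mu\,r(S)(M-t)+\mu|\cN|\le t(L-1).
\end{equation}
\end{lemma}

\begin{proof}
Consider the square matrix
\[
C(x)=\big(F_\alpha(x+j)\,\ba^{j\alpha}\big)_{0\le j<t,\ \alpha\in S}.
\]
Its determinant has degree at most $N=\sum_\alpha\deg F_\alpha\le t(L-1)$.
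The coefficient of $x^N$ is the product of the leading coefficients of the
$F_\alpha$ and the Vandermonde determinant $\det(\ba^{j\alpha})$. The
numbers $\ba^\alpha$ are distinct by multiplicative independence, so
$\det C(x)\ne0$.

Suppose that there are $k$ linearly independent vectors $w\in K^S$ for
which all entries of $C(x)w$ are divisible by $(x-x_0)^\mu$. Completing
them to a basis, we see that $(x-x_0)^{\mu k}$ divides $\det C(x)$.

Let $1\le m\le M-t$. For a linear form $\phi$ on $K[y]$ vanishing on $I$,
take $w_\alpha=\ba^{m\alpha}\phi(y^\alpha)$. These vectors form a space of
dimension $r(S)$. The $j$th entry of $C(x)w$ is
$\phi(F(x+j,\ba^{m+j}y))$, which is divisible by $(x-m)^\mu$ in view of
\eqref{2.3}. Thus $\det C(x)$ vanishes at $m$ to order at least
$\mu\,r(S)$.

For $n\in\cN$ take $w_\alpha=\ba^{(n-1)\alpha}$. The $j$th entry of $C(x)w$
is $F(x+j,\ba^{n+j-1})$, which is divisible by $(x-n)^\mu$ in view of
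\eqref{2.4}. Thus $\det C(x)$ vanishes at $n$ to order at least $\mu$.

Counting these zeros gives \eqref{2.5}.
\end{proof}

\begin{remark}
The determinant above is a Casoratian. It plays the part of the Wronskian
in Dyson's lemma \cite{Dy}.
\end{remark}

\section{Proof of Theorem 1.1}

Let $v$ be large in terms of $K,\ba,\delta$ and $\kappa$, and set
\[
\mu=\Big\lfloor\frac v2\Big\rfloor,\qquad
T=\lceil v^{\kappa/2}\rceil,\qquad
D=\lceil v^{3/(s+3)}\rceil,\qquad
\xi=D+\frac{T^2}{D^s}\,v\log v.
\]
Then $16/\delta\le T\le v$. Since $\kappa/2<s/(s+3)$, we have
\begin{equation}\label{3.1}
\frac{T\xi}v=\frac{TD}v+\frac{T^3}{D^s}\log v\longrightarrow0
\qquad(v\to\infty).
\end{equation}

Suppose that $\cP$ has upper density greater than $\delta$ and that
\eqref{1.2} fails. Let $I$ be the ideal of those $f\in K[y]$ for which
$f(\ba^{p-1})\equiv0\pmod{p^v}$ for all but finitely many $\fp\in\cP$. Then
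$I$ contains no monomial, and
\[
\dim_KK[y]/I=\lambda_v(\cP)\le T^2.
\]
Among the nonempty subsets of $\{0,\ldots,D-1\}^s$, choose $S$ so that
$\theta=r(S)/|S|$ is as small as possible. Then
\begin{equation}\label{3.2}
0<\theta\le\frac{T^2}{D^s},\qquad\text{and}\qquad
\theta|S'|\le r(S')\le T^2\quad\text{for all }S'\subseteq S.
\end{equation}

Take $M$ and $\cN$ as in Lemma \ref{L2}, with $t=D^s$. Throughout this
section $M$ is sufficiently large in terms of all the preceding data,
including $v$, $\cP$ and $S$. The constants implied by $\ll$ depend only
on $K$, $\ba$ and $\delta$. Put
\[
\ve=\frac\delta{16T},\qquad
L=\lceil(1+\ve)\theta\mu M\rceil,\qquad
H=\Big\lfloor\frac Mv\Big\rfloor.
\]
The prime number theorem gives $d_H^v\le e^{2Hv}\le e^{2M}$. For
$0\le n\le(T+2)M$ we have $n/H\le2v(v+2)$, and by \eqref{3.2} we have
$L\log v\ll M\xi$. So Lemma \ref{L3} yields
\begin{equation}\label{3.3}
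\log\big(1+|d_H^i\Delta_l^{[i]}(n)|\big)\ll M\xi
\qquad(i<\mu,\ l<L,\ 0\le n\le(T+2)M).
\end{equation}
Fix a positive integer $b$, depending only on $\ba$, with all $ba_i\in\cO$.
For $\alpha\in S$ and $n\in\N$,
\begin{equation}\label{3.4}
b^{sDn}\ba^{n\alpha}\in\cO\qquad\text{and}\qquad
\log\|b^{sDn}\ba^{n\alpha}\|\ll Dn.
\end{equation}

\begin{lemma}\label{L6}
There are $c_{\alpha,l}\in\cO$, not all zero, with
$\log\max\|c_{\alpha,l}\|\ll TM\xi$, such that the polynomial
\[
F(x,y)=\sum_{\alpha\in S}\sum_{l=0}^{L-1}c_{\alpha,l}\Delta_l(x)y^\alpha
\]
satisfies
\begin{equation}\label{3.5}
F^{[i]}(m,\ba^my)\in I\qquad(0\le i<\mu,\ 1\le m\le M).
\end{equation}
\end{lemma}

\begin{proof}
There are $\gamma_{k,\alpha}\in\cO$, independent of $M$, such that a
polynomial $\sum_{\alpha\in S}z_\alpha y^\alpha$ lies in $I$ if and only if
$\sum_\alpha\gamma_{k,\alpha}z_\alpha=0$ for $k=1,\ldots,r(S)$. Hence
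\eqref{3.5} is equivalent to the system
\[
\sum_{\alpha\in S}\sum_{l=0}^{L-1}\gamma_{k,\alpha}\cdot
d_H^i\Delta_l^{[i]}(m)\cdot b^{sDm}\ba^{m\alpha}\cdot c_{\alpha,l}=0,
\]
indexed by $k$, $i$ and $m$. It has $R=r(S)\mu M$ equations and
$U=|S|L\ge(1+\ve)R$ unknowns. By \eqref{2.2}, \eqref{3.3} and \eqref{3.4},
its coefficients lie in $\cO$, and we may apply Lemma \ref{L1} with
$\log(UB)\ll M\xi$. The $\gamma_{k,\alpha}$ do not affect this estimate
because $M$ is large. As $R/(U-R)\le1/\ve\ll T$, the lemma follows.
\end{proof}

\begin{lemma}\label{L7}
Let $F$ be as in Lemma \ref{L6}, and let $n$ be an integer with
$2M<n\le(T+2)M$ and $W(n)\ge\delta M/3$. Then
\[
F^{[i]}(n,\ba^{n-1})=0\qquad(0\le i<\mu).
\]
\end{lemma}

\begin{proof}
The $\cO$-module $I\cap\bigoplus_{\alpha\in S}\cO y^\alpha$ is finitely
generated and does not depend on $M$. Since $M$ is large, for every
$\fp\in\cP$ with $p>M$ the $a_i$ are $\fp$-adic units, and all elements $f$
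of this module satisfy
\begin{equation}\label{3.6}
f(\ba^{p-1})\equiv0\pmod{p^v}.
\end{equation}
Clearing a denominator prime to $\fp$, we obtain \eqref{3.6} for every
$f\in I$ which is supported on $S$ and has $\fp$-integral coefficients.

Put $G(x)=F(x,\ba^{n-1})$. Let $0\le i<\mu$, and assume inductively that
$G^{[j]}(n)=0$ for all $j<i$. The number
\[
Z=d_H^i\,b^{sD(n-1)}G^{[i]}(n)
\]
lies in $\cO$. Suppose that $Z\ne0$. By \eqref{3.3}, \eqref{3.4} and Lemma
\ref{L6},
\begin{equation}\label{3.7}
\log|N_{K/\Q}(Z)|\ll TM\xi+M\xi+DTM\ll TM\xi.
\end{equation}

Let $\fp\in\cP$ with $n-M\le p<n$, and put $m=n-p$. Then $1\le m\le M$ and
$p>M\ge H$, so $F$ and $G$ have $\fp$-integral coefficients. Observe that
\[
\ba^{n-1}=\ba^m\ba^{p-1}.
\]
Thus for $j<\mu$ the number $G^{[j]}(m)$ is the value at $y=\ba^{p-1}$ of
the polynomial $F^{[j]}(m,\ba^my)$. By \eqref{3.5} and \eqref{3.6},
\[
G^{[j]}(m)\equiv0\pmod{p^v}\qquad(0\le j<\mu).
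\]
As $i+\mu\le v$, Lemma \ref{L4} shows that $Z\in\fp^\mu$.

This holds for every prime counted in $W(n)$. Therefore
\[
\log|N_{K/\Q}(Z)|\ge\mu W(n)\ge\frac{\delta vM}9.
\]
Comparing with \eqref{3.7} we get $v\ll T\xi$. By \eqref{3.1} this is false
once $v$ exceeds a bound depending only on $K,\ba,\delta$ and $\kappa$. So
$Z=0$, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The polynomial $F$ is nonzero, because the $\Delta_l$ have distinct
degrees. Let $S'\subseteq S$ be the set of $\alpha$ for which $y^\alpha$
occurs in $F$. By Lemma \ref{L2}, we can apply Lemma \ref{L7} to $n+j$ for
all $n\in\cN$ and $0\le j<D^s$. Together with \eqref{3.5}, this verifies the
hypotheses of Lemma \ref{L5} for $S'$. Using \eqref{3.2} we obtain
\begin{align*}
\mu\,r(S')(M-D^s)+\mu|\cN|
&\le|S'|(L-1)\le(1+\ve)\theta|S'|\mu M\\
&\le(1+\ve)\,r(S')\mu M.
\end{align*}
Hence
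\[
\frac{\delta TM}8\le|\cN|\le r(S')(\ve M+D^s)\le\frac{\delta TM}{16}+T^2D^s.
\]
This is impossible for large $M$, and so \eqref{1.2} holds.
\end{proof}

\section{Proofs of Theorem 1.2 and Corollary 1.2}

\begin{proof}[Proof of Theorem \ref{T2}]
The logarithm is injective on $1+p\Z_p$ for odd $p$, and $a$ is not a root
of unity. So $\ell_\fp(a)\ne0$. After dividing each $P_i$ by a power of
$X$, we may therefore assume that $P_i(0,Y)\ne0$. If some $P_i(0,0)$ is
nonzero, then reduction modulo $p$ shows that \eqref{1.4} holds for only
finitely many primes. So we may suppose that each $P_i(0,Y)$ vanishes at
$Y=0$, say to order $e_i\ge1$.

Consider the local ring
\[
A=K[[u_0,u_1,u_2,u_3]]\big/\big(P_1(u_0,u_1),P_2(u_0,u_2),P_3(u_0,u_3)\big).
\]
Its quotient
\[
A/u_0A\cong K[[u_1,u_2,u_3]]/(u_1^{e_1},u_2^{e_2},u_3^{e_3})
\]
has finite dimension over $K$, so $A$ has Krull dimension at most one. For
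any fixed $v$, all but finitely many primes satisfying \eqref{1.4} also
satisfy the corresponding congruences \eqref{1.3}. By Corollary \ref{C1}
with $s=4$, their upper density is at most $\delta$ for every
$0<\delta<1$. Hence it is zero.

If all three pairs $\ell(a),\ell(b_i)$ were algebraically dependent, then
\eqref{1.4} would hold, with suitable nonzero $P_i$, for all but finitely
many primes. These have density $1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
(i) Three exceptions $r_1,r_2,r_3$ would contradict Theorem \ref{T2},
applied to $q,r_1,r_2,r_3$ with $K=\Q$.

(ii) Suppose that $P(\ell(a),\ell(\beta))=0$ in $\cR_K$ for some nonzero
$P\in K[X,Y]$. Let $K'$ be the Galois closure of $K$ over $\Q$, and let
$\sigma\in\operatorname{Gal}(K'/\Q)$. If $\iota:K'\to\Q_p$ is a prime of
$K'$, then the restriction of $\iota\circ\sigma$ to $K$ is a prime of $K$.
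For large $p$ the relation holds at this prime. Since $\sigma a=a$, we get
\[
P^\sigma(\ell(a),\ell(\sigma\beta))=0\quad\text{in }\cR_{K'},
\]
where $P^\sigma$ is obtained by applying $\sigma$ to the coefficients of
$P$. Choosing $\sigma$ so that $\sigma\beta$ runs through the three given
conjugates, we contradict Theorem \ref{T2} for $K'$.

Finally, let $\zeta=e^{2\pi i/5}$. The number $2-\zeta$ has norm $31$, and
$31$ splits completely in $\Q(\zeta)$. So the four conjugates of $2-\zeta$
generate the four distinct prime ideals above $31$. Together with $2$ they
are multiplicatively independent, as required.
\end{proof}

\end{document}
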